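# Two-dimensional Bose gas of tilted dipoles: condensate depletion at the roton instability beyond the Bogoliubov approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the condensate of a weakly interacting two-dimensional dipolar Bose gas survives the roton instability. The gas is stabilized by three-body repulsion, and all estimates concern the exact many-body ground state, uniformly in the size of the system. The condensate fraction is positive before, at and beyond the instability, for every tilt angle. For tilted dipoles and an interval of three-body couplings, the depletion at the threshold tends to zero in the limit of weak, short-range coupling. At one three-body coupling the same holds for dipoles normal to the layer, although their Bogoliubov depletion is infinite. Slightly beyond the threshold, local density waves coexist with an almost complete condensate. The proof combines a sharp nonlinear stability inequality with a path-integral estimate of long-range coherence.

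PACS numbers: 03.75.Hh, 03.75.Nt, 05.30.Jp

## I. INTRODUCTION

Dipolar Bose gases develop a roton minimum even at weak coupling [1]. Rotons have been observed with magnetic atoms [2], and stripe states have been reported in a two-dimensional (2D) gas of tilted dipoles [3]. A basic question is what happens to the condensate when the roton energy goes to zero.

We set $\hbar=m=z_0=1$, where $z_0$ is the oscillator length across the layer. Let $1/\lambda$ be the mean-field density and $\lambda U(\mathbf k)$ the interaction amplitude. Bogoliubov theory gives the spectrum and the depletion

$$\omega_{\mathbf k}^2=k^2\Big(\frac{k^2}{4}+U(\mathbf k)\Big),\qquad \frac{n-n_0}{n}\approx\lambda\int\frac{d\mathbf k}{(2\pi)^2}\frac{(\omega_{\mathbf k}-k^2/2)^2}{2k^2\omega_{\mathbf k}},\tag{1}$$

where $n$ and $n_0$ are the total and condensate densities. For dipoles normal to the layer, the spectrum at the threshold vanishes on a circle and the integral diverges [4,5]. This has been interpreted as loss of the condensate.

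Fedorov, Kurbakov, Shchadilova and Lozovik [6] showed that a tilt leaves only two zeros, so that the integral converges. This makes the approximation self-consistent, but they left the loop corrections in an infinite system open. Later work found supersolids stabilized by three-body repulsion, using the Gross–Pitaevskii functional for normal [7] and tilted [8] dipoles. That description presupposes a condensate.

Rigorous results have concerned other regimes. The dipolar Gross–Pitaevskii energy has been derived in a scaling limit for trapped gases [9]. Recent preprints prove condensation and the Bogoliubov depletion law in the thermodynamic limit for dilute 3D gases with nonnegative finite-range potentials [10]. Those gases have no roton.

Here we bound the exact depletion through the roton instability. We keep the parameters of Ref. [6]: the tilt $\theta$, the ratio of scattering lengths $\alpha$, and the dimensionless density $\gamma$. Weak coupling means $\lambda\to0$ with these fixed. To obtain a Hamiltonian with a ground state, we give the interaction a short range $\ell$ and add a three-body coupling $g$. Let $k_r$ be the roton momentum and $\varepsilon$ the distance beyond the threshold of Ref. [6]. Section II gives precise definitions.

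All statements hold for small enough $\lambda$ and all box sizes $L\ge L_0$, with the restriction on $\lambda$ independent of $L$. Positive constants $c,C,L_0$ may depend on every parameter except $\lambda$ and $L$. Constants $c_0,C_0$ depend only on $\gamma$ and $\theta$. Their values may change between occurrences. We prove three results.

**(i) Condensation.** For all $\gamma>0$, $\alpha$, $\theta$ and $0<g<2U(0)$, we have $n_0/n\ge c$, whether or not the spectrum (1) is real.

**(ii) Depletion at the threshold.** Let $\varepsilon\le c_0$ and $g_*=3k_r^2/8$. Assume either $0<\theta<\pi/2$ and $|g-g_*|\le c_0$, or $\theta=0$ and $g=g_*$. Then

$$\frac{n-n_0}{n}\le C_0\max(\varepsilon,0)+C\sqrt\lambda .\tag{2}$$

**(iii) Local density waves.** In the tilted case of (ii), let $\varepsilon\ge C_0\ell^2$. Then the density has fluctuations of relative amplitude of order $\sqrt\varepsilon$, which persist as $\lambda\to0$. Their wave vectors are concentrated within a distance of order $\sqrt\varepsilon$ of $(0,\pm k_r)$.

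Our coherence estimate averages a change of measure over random routes and bounds its second moment. This idea comes from Refs. [11,12]. It was applied to bosons in Ref. [10], with routes in 3D space. Our routes run through the plane and imaginary time, and world lines are reconnected in the spirit of the worm algorithm [13].

Section II proves the stability inequality, and Sec. III proves the coherence estimate. Section IV derives (i)–(iii). We comment on experimental parameters in Sec. V and conclude in Sec. VI.

## II. STABILITY PROBLEM

### A. Hamiltonian

The interaction of Ref. [6] can be written as

$$U(\mathbf k)=-A+M(k)+Q(\mathbf k),\qquad A=\frac{\gamma(1-\alpha)}3,\tag{3}$$

where

$$M(k)=\int d\nu(q)\,u_q(k),\qquad u_q(k)=\frac{q^2}{k^2+q^2},\qquad d\nu=\gamma\cos^2\theta\,\frac{e^{-q^2/2}dq}{\sqrt{2\pi}},$$

$$Q(\mathbf k)=\gamma\sin^2\theta\int\frac{e^{-q^2/2}dq}{\sqrt{2\pi}}\,\frac{k_x^2}{k^2+q^2}.$$

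The particles $X=\{x_1,\dots,x_N\}$ move on a square torus of side $L$. Let $\eta$ be a smooth radial probability density supported in $|x|\le\ell\le1$. Define the normalized density $\rho(x)=\lambda\sum_i\eta(x-x_i)$ and put $\delta=\rho-1$. The grand-canonical Hamiltonian is

$$H=-\frac12\sum_i\Delta_i+V(X),\qquad \lambda V=\mathcal V[\rho]=\frac12(\delta,U\delta)+\frac g6\int\delta^3 .\tag{4}$$

Here functions of $\mathbf k$ act as Fourier multipliers. The Bogoliubov theory of (4) is Eq. (1) with $U$ replaced by $\hat\eta^2U$, so it reduces to that of Ref. [6] as $\ell\to0$.

Some stabilizing term is necessary. If $g=0$, $A>0$ and $\ell$ is small, a narrow stripe has a negative energy quadratic in its density, and there is no ground state.

Expanding (4) gives, up to a constant,

$$V=\frac\lambda2\sum_{i,j}v(x_i-x_j)+\frac g{6\lambda}\int\rho^3-\mu N,\qquad \hat v=\hat\eta^2(U-g),\qquad \mu=U(0)-\frac g2 .\tag{5}$$

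Thus the hypothesis of (i) says that $g>0$ and $\mu>0$. The potential $v$ is bounded and has a dipolar tail:

$$|v(x)|\le CJ(x),\qquad J(x)=(1+|x|)^{-3},$$

where $|x|$ is the torus distance. Uniformly in $L$, we have $\int J\le C$, $J*J\le CJ$ and $J(x+y)\le J(x)(1+|y|)^3$.

Let $E_0$ be the lowest energy over all $N$. The cubic term ensures that it is attained. Let $\Psi$ be the normalized ground state in any minimizing sector, and let $\langle\cdot\rangle$ denote its expectation. By the Perron–Frobenius theorem, $\Psi$ is positive and translation invariant, and $\mathcal H=H-E_0\ge0$ even on functions without Bose symmetry. We put $n=N/L^2$ and $n_0=N_0/L^2$, where $N_{\mathbf k}$ are the mean momentum occupations.

### B. Threshold of the roton instability

Let $\theta<\pi/2$. The representation

$$M(k)=\gamma\cos^2\theta\int_0^\infty t\,e^{-kt-t^2/2}\,dt$$

shows that $M'<0$ and $M''>0$. For $a>0$ define

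$$A_c(a)=\min_{k\ge0}\Big[M(k)+\frac{k^2}{4a}\Big].\tag{6}$$

The unique minimizer $k(a)>0$ solves $M'(k)=-k/2a$, and $k'(a)>0$. Since $A_c'(a)=-M'(k(a))^2$, it follows that $A_c''>0$.

The spectrum (1) first touches zero at $A=A_c(1)$, with momentum $k_r=k(1)$. We define $\varepsilon=A-A_c(1)$ and note that $A_c'(1)=-k_r^2/4$.

Convexity of $M$ gives $M(0)\ge M(k_r)+k_r^2/2$. Hence

$$\mu\ge \frac{k_r^2}{16}-\varepsilon-\frac{g-g_*}2,$$

so the hypotheses of (ii) imply that of (i).

### C. Stability against arbitrary density modulations

Consider the mean-field energy

$$\mathcal E[\rho]=\frac12\int|\nabla\sqrt\rho|^2+\mathcal V[\rho].$$

The roton zeros are the circle $k=k_r$ for $\theta=0$, and the points $(0,\pm k_r)$ otherwise. Let $d(\mathbf k)$ be the distance to this set, truncated at 1. Let $p(\delta)=\min(\delta^4,|\delta|^3)$.

We show that, under the hypotheses of (ii), every smooth $\rho\ge0$ satisfies

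$$\mathcal E[\rho]\ge c_0\Big[\int p(\delta)+(\delta,d^2\delta)\Big]-\frac\varepsilon2\int\delta^2 .\tag{7}$$

In particular, the uniform state is the unique global minimizer up to and including the threshold. The dependence on $\varepsilon$ is explicit, so we may set $\varepsilon=0$.

First let $g=g_*$. We assign to each local density its own roton momentum by defining

$$f_q(\rho)=\int_1^\rho u_q(k(a))\,da .$$

The equation for $k(a)$ gives

$$\int d\nu\,\frac{f_q'(a)^2}{q^2}=\frac1{4a},\qquad \int d\nu\,\big[2f_q'(a)-f_q'(a)^2\big]=A_c(a).\tag{8}$$

Since $u_q^{-1}=1+k^2/q^2\ge1$, completing the square yields

$$\frac12(\delta,u_q\delta)\ge\int\Big[f_q\delta-\frac{f_q^2}2-\frac{|\nabla f_q|^2}{2q^2}\Big]+\frac12\|u_q\delta-f_q\|^2,$$

where $f_q=f_q(\rho(x))$.

Integrate this inequality over $\nu$. By the first identity in (8), the gradient term cancels the kinetic energy exactly. Next use the Cauchy–Schwarz bound $f_q^2\le\delta\int_1^\rho f_q'^2\,da$ and the second identity. Finally, the choice of $g_*$ gives

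$$\frac{g_*}6\delta^3=-\frac\delta2\int_1^\rho A_c'(1)(a-1)\,da .$$

Altogether,

$$\mathcal E\ge\int dx\,\frac\delta2\int_1^\rho\big[A_c(a)-A_c(1)-A_c'(1)(a-1)\big]da+\frac12\int d\nu\,\|u_q\delta-f_q\|^2+\frac12(\delta,Q\delta).\tag{9}$$

Because $A_c''>0$, the square bracket is at least $c_0\min((a-1)^2,|a-1|)$. The first term is therefore at least $c_0\int p(\delta)$.

The bounds $0\le u_q\le1$ and $|\partial_ku_q|\le1/2k$ imply $|f_q-u_q(k_r)\delta|^2\le C_0p(\delta)$, uniformly in $q$. Thus (9) also controls the quadratic form with multiplier

$$\int d\nu\,[u_q(k)-u_q(k_r)]^2+Q(\mathbf k).$$

Restricting the integral to $1\le q\le2$ bounds it below by $c_0\min(1,(k-k_r)^2)$. For $\theta\ne0$ we also have $Q\ge c_0k_x^2$ when $k\le k_r+1$. The multiplier is therefore at least $c_0d^2$, which proves (7) for $g=g_*$.

For tilted dipoles the inequality persists when $g$ is varied, because three soft momenta cannot sum to zero. To see this, put $\bar\delta=\min(\delta,1)$. Each of $\bar\delta^4$, $(\delta-\bar\delta)^2$ and $|\delta^3-\bar\delta^3|$ is at most $p(\delta)$.

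Write $\bar\delta=\delta_1+\delta_2$, where $\delta_1$ is obtained with a smooth even momentum cutoff. The cutoff equals 1 within $k_r/8$ of $(0,\pm k_r)$ and vanishes beyond distance $k_r/4$. Then $\int\delta_1^3=0$, and Young's inequality gives $\|\delta_1\|_4\le C_0\|\bar\delta\|_4$. Also,

$$\|\delta_2\|_2^2\le C_0\Big[\int p(\delta)+(\delta,d^2\delta)\Big].$$

Using $\bar\delta^3-\delta_1^3=\delta_2(\bar\delta^2+\bar\delta\delta_1+\delta_1^2)$, we obtain

$$\Big|\int\delta^3\Big|\le\int p(\delta)+C_0\|\delta_2\|_2\|\bar\delta\|_4^2\le C_0\Big[\int p(\delta)+(\delta,d^2\delta)\Big].$$

Hence (7) holds for $|g-g_*|\le c_0$.

## III. LONG-RANGE COHERENCE OF THE GROUND STATE

Slow variations of the phase cost little energy, so (7) alone does not imply condensation. We now supply the missing estimate, assuming only $g>0$ and $\mu>0$.

We treat configurations as finite sets with measure $dX=dx_1\cdots dx_N/N!$. The notation $X\pm z$ means adding or removing a point. Then

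$$\int dX\sum_{z\in X}F(X-z,z)=\int dX\int dz\,F(X,z).\tag{10}$$

Define $\Theta_x\ge0$ by

$$\Theta_x(X)^2=\sum_{z\in X}\eta(z-x)\Psi(X-z)^2 .$$

This is the probability density of a ground-state configuration with one extra point added near $x$. We will prove that it hardly depends on where the point was added:

$$\|\Theta_x-\Theta_0\|^2\le C\sqrt\lambda\quad\text{for all }x.\tag{11}$$

### A. Bounds on the local density

Put $D(x)=\lambda\sum_iJ(x-x_i)$, which is comparable to $(J*\rho)(x)$. From (5),

$$|V(X+z)-V(X)+\mu|\le C[\lambda+D(z)+D(z)^2],\tag{12}$$

$$|V(X+z+z')-V(X+z)-V(X+z')+V(X)|\le C\lambda J(z-z')[1+D(z)].\tag{13}$$

We claim that in every particle-number sector, with or without Bose symmetry,

$$D(x)^3\le C(1+\lambda\mathcal H),\qquad D(x)\ge c-C\lambda\mathcal H .\tag{14}$$

For the first inequality we remove particles. Put $h_i=J(x-x_i)/2$. Apply the IMS localization formula to the partition of unity

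$$\prod_{i\in I}\sqrt{h_i}\,\prod_{i\notin I}\sqrt{1-h_i},$$

indexed by subsets $I$ of the particles. The localization error is at most $C\sum_ih_i$. In the term indexed by $I$, use $\mathcal H\ge V(X)-V(X\setminus I)$.

In the resulting average over $I$, a pair term is removed with probability at most $h_i+h_j$. Each three-body term containing $i$ is nonnegative and is removed with probability at least $h_i$. Using $2\rho(y)\rho(y')\le\rho(y)^2+\rho(y')^2$ and $J*J\le CJ$, we find

$$\lambda\mathcal H\ge\int dy\,J(x-y)\,[c\rho^3-C\rho^2-C\rho](y)\ge cD(x)^3-C .$$

The last step uses Jensen's inequality.

For the second inequality we add $j$ distinguishable particles. Place them in a normalized orbital of fixed compact support around $x$, with kinetic energy at most $\mu/4$. Positivity of $\mathcal H$ in the larger sector and (12) give

$$0\le\mathcal H+j\Big[-\frac{3\mu}4+C(D+D^2)+C(\lambda j+\lambda^2j^2)\Big],\qquad D=D(x).$$

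Taking $j=\lfloor c/\lambda\rfloor$ with small $c$ yields $D+D^2\ge c-C\lambda\mathcal H$. Now use $D^2\le D/a+aD^3$ with a small fixed $a$, together with the first inequality. This proves (14).

We also need a version with compact support. Let $\chi(x)=\max(1-|x-y|/R,0)$, where $L\ge10R$. Then

$$\chi^2*J\le2\Big(\int J\Big)\chi^2+b,\qquad b(x)=2\int dx'\,J(x-x')[\chi(x)-\chi(x')]^2 .$$

With $J_R(x)=(1+|x-y|/R)^{-3}$, direct integration gives

$$b+|\nabla\chi|^2\le \frac CR J_R\le \frac CR\,J*J_R .$$

The first inequality in (14) therefore gives $\lambda\sum_i(b+|\nabla\chi|^2)(x_i)\le CR(1+\lambda\mathcal H)$. The second gives $\lambda\sum_i(\chi^2*J)(x_i)\ge R^2(c-C\lambda\mathcal H)$. These constants do not depend on $R$. We now fix a sufficiently large $R$ and obtain

$$\lambda\sum_i(\chi^2-8|\nabla\chi|^2)(x_i)\ge1-C\lambda\mathcal H .\tag{15}$$

### B. Paths in a unit interval of imaginary time

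Let $W_{ab}$ be the unnormalized Wiener measure of paths from $a$ to $b$ in time 1. Let $\Omega$ be a family of paths from $X$ to $Y$, with configuration $X_s$ at time $s$. The Feynman–Kac kernel of $e^{-\mathcal H}$ is the total mass $P(X,Y)$ of

$$P(X,Y;d\Omega)=e^{-S(\Omega)}\sum_{\pi:X\to Y}\prod_{x\in X}W_{x,\pi x},\qquad S(\Omega)=\int_0^1[V(X_s)-E_0]\,ds,$$

where $\pi$ runs over bijections.

For $G(\Omega)\ge0$, let $P_G$ be the operator with kernel $\int P(X,Y;d\Omega)G(\Omega)$. Call $G$ *tame* if $\|P_{G^j}\|\le C_j$ for every integer $j\ge1$, uniformly in $\lambda$, $L$ and the particle number.

Constants are tame because $\mathcal H\ge0$. The Cauchy–Schwarz inequality gives $\|P_{FG}\|^2\le\|P_{F^2}\|\|P_{G^2}\|$. Hence sums and products of tame functions are tame. By Jensen's inequality, so are integrals of uniformly tame functions against measures of bounded mass. We need two examples.

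First, for any fixed continuous curve $\zeta$ and constant $K$, the function

$$\exp\Big(K\int_0^1D(\zeta(s))^2\,ds\Big)\tag{16}$$

is tame, uniformly in $\zeta$. Here $D$ is evaluated in $X_s$. Indeed, (14) gives $jKD^2\le\mathcal H+C_j$, which bounds the corresponding time-dependent propagator.

Second, let $B$ be the disc of radius $R$ centered at $y$. Let $m(\Omega)$ count the paths with both ends in $B$. Then

$$[\lambda\max(m,1)]^{-1}\ \text{is tame.}\tag{17}$$

We prove this with exponential weights, following Davies' method [14]. Label the particles, choose signs $e_i=\pm1$ and $0<\kappa\le1$, and set

$$F_s=\sum_i\big[2\sqrt\kappa\,e_i\chi(x_i)-\kappa s\chi(x_i)^2\big].$$

The Hermitian part of the generator of $e^{F_s}e^{-s\mathcal H}e^{-F_0}$ is

$$-\mathcal H+\partial_sF_s+\frac12|\nabla F_s|^2\le-\mathcal H-\kappa\sum_i(\chi^2-8|\nabla\chi|^2)(x_i).$$

By (15), this is at most $-\kappa/\lambda$ for a small fixed $\kappa$.

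Let $\chi_{i0}$ and $\chi_{i1}$ be the values of $\chi$ at the two ends of path $i$. Averaging over the signs produces the path weight

$$\prod_i e^{-\kappa\chi_{i1}^2}\cosh\big[2\sqrt\kappa(\chi_{i1}-\chi_{i0})\big]\ge e^{-2\kappa\sum_i\chi_{i0}\chi_{i1}}\ge e^{-2\kappa m}.$$

We used $\cosh2t\ge e^{t^2}$ for $|t|\le1$. Thus $\|P_{\exp(-2\kappa m)}\|\le e^{-\kappa/\lambda}$. It follows that the event $m\le1/4\lambda$ contributes an operator of norm at most $e^{-\kappa/2\lambda}$, which proves (17).

Below, $G$ denotes a tame function that may change from line to line.

### C. Insertion of one particle

Call a path *short* if both its ends lie in $B$ and it stays within $2R$ of $y$. For a short path $\xi$ from $a$ to $b$, put $\beta(\xi)=1/W_{ab}(\text{short paths})$. For other paths put $\beta=0$. Then $\beta\le C$.

Fix $z,w\in B$. We turn a family from $X$ to $Y$ into a family from $X+z$ to $Y+w$ by choosing uniformly among $m+1$ options:

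- add a short path $z\to w$;
- replace one of the $m$ paths $a\to b$ with $a,b\in B$ by short paths $z\to b$ and $a\to w$.

Each new path is drawn from the probability measure $\beta W$. Every option increases $m$ by one.

To describe the reverse operation, let $\xi_1\in\Omega$ be the path starting at $z$, and $\xi_2\in\Omega$ the path ending at $w$. For a function $F$ of the smaller family, define

$$\mathcal RF(\Omega)=\frac{e^{S(\Omega)}}{m(\Omega)}\begin{cases}\beta(\xi_1)\,(e^{-S}F)(\Omega-\xi_1),&\xi_1=\xi_2,\\[4pt] \beta(\xi_1)\beta(\xi_2)\displaystyle\int W_{\xi_2(0),\xi_1(1)}(d\xi_0)\,(e^{-S}F)(\Omega-\xi_1-\xi_2+\xi_0),&\xi_1\ne\xi_2.\end{cases}\tag{18}$$

This is understood to vanish unless $\xi_1$ and $\xi_2$ are short. We then have the exact identity

$$\int P(X+z,Y+w;d\Omega)\,\mathcal RF(\Omega)=\int P(X,Y;d\Omega)\,F(\Omega).\tag{19}$$

Indeed, $e^{S(\Omega)}$ cancels the interaction weight, and each removed path integrates to one. In terms of the smaller family, the two cases of (18) then have weights $1/(m+1)$ and $m/(m+1)$.

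Put $r(\Omega;z,w)=\mathcal R1$. To estimate it, write $\xi_0$ as the straight segment between its endpoints plus a curve $\zeta$. The measure of $\zeta$ is a sum, over windings $\mathbf j\in\mathbb Z^2$, of Brownian bridge laws from $0$ to $\mathbf jL$. Their weights are at most $Ce^{-c|\mathbf j|^2L^2}$. Thus this measure is dominated by one that does not depend on the endpoints, and under which all moments of $\|\zeta\|_\infty$ are bounded.

By (12), the change of $S$ in (18) is at most

$$C\int_0^1\big[1+D(y)^2+D(y+\zeta(s))^2\big]ds$$

in absolute value. Also, the number of short paths is at most $(C/\lambda)\int_0^1D(y)\,ds$. Equations (16) and (17) give, uniformly in $z$ and $w$,

$$r\le\lambda G,\qquad \#\{\text{short paths}\}\le G/\lambda .\tag{20}$$

As a first consequence, define

$$\Phi(X)=\max\{\Psi(X-w):w\in X,\ \eta(w)>0\},$$

with $\Phi=0$ if there is no such point. Take $y=0$. Apply (19) to $\Psi=e^{-\mathcal H}\Psi$, average $z$ with weight $\eta$, and use (10). This gives

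$$\Psi(X-w)=\int dY\int P(Y,X;d\Omega)\sum_{z\in Y}\eta(z)\Psi(Y-z)\,r(\Omega;z,w).$$

By Cauchy–Schwarz and (20), the sum is at most $\sqrt\lambda\,G\,\Theta_0(Y)$ for every $w$. Therefore

$$\|\Phi\|\le C\sqrt\lambda .\tag{21}$$

### D. Two insertions

Consider a second disc $B'$ with center $y'$, and mark all its quantities with primes. Write $J_*=J(y-y')$. If the discs meet, then $J_*\ge c$.

For $z\ne z'$ and $w\ne w'$, put $r_2=\mathcal R\mathcal R'1$. Applying (19) twice gives

$$\int P(X,Y;d\Omega)\,r_2=P(X-z-z',Y-w-w').\tag{22}$$

We compare $r_2$ with the product $rr'$. For fixed $\Omega$, regard both as matrices with rows $(z,z')$ and columns $(w,w')$.

In a nonzero entry, every index is an endpoint of a path of $\Omega$ that is short for one of the discs. This is also true for $r_2$, because $\xi_0$ inherits its endpoints from $\xi_1$ and $\xi_2$. Each index therefore takes at most $G/\lambda$ values.

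The first removal changes $m'$ by at most 2, and does not change it if the discs are disjoint. The argument for (20) consequently bounds all entries of both matrices by $\lambda^2G$. There are three kinds of entries.

(a) The sets $\{\xi_1,\xi_2\}$ and $\{\xi_1',\xi_2'\}$ are disjoint. Then $rr'$ and $r_2$ are integrals over the same restored paths, and their integrands differ by two factors.

The first is the ratio of the two values of $m'$. By (17), it differs from 1 by at most $\lambda J_*G$. The second is the exponential of the mixed second difference of $S$ under the two removals. Summing (13) over pairs of changed paths bounds this difference by

$$C\lambda J_*(1+\|\zeta\|_\infty)^3(1+\|\zeta'\|_\infty)^3\int_0^1\big[1+D(y)+D(y+\zeta(s))\big]ds .$$

Here $\zeta=0$ if no path is restored. Using $|e^a-e^b|\le|a-b|(e^a+e^b)$ and (16), we find $|rr'-r_2|\le\lambda^3J_*G$. This part of the difference has matrix norm at most $\lambda J_*G$.

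(b) We have $z\ne z'$ and $w\ne w'$, but $\xi_1=\xi_2'$ or $\xi_2=\xi_1'$. A nonzero entry requires the discs to meet. In each case one row index determines one column index, and conversely. Each row and column thus contains at most $G/\lambda$ such entries. By the Schur test, this part also has norm at most $\lambda J_*G$.

(c) We have $z=z'$ or $w=w'$, so only $rr'$ is defined. Again the discs must meet. Counting entries bounds the Hilbert–Schmidt norm by $\sqrt\lambda J_*G$ when exactly one equality holds, and by $\lambda J_*G$ when both hold.

### E. Average over routes

Let $T=\lceil L\rceil$. A *route through $x$* is a sequence $\Gamma_t$, $-T\le t\le T$, with

$$\Gamma_{\pm T}=0,\qquad \Gamma_0=x,\qquad |\Gamma_{t+1}-\Gamma_t|\le R-1 .$$

On histories of $N+1$ particles, define the measure

$$d\mathcal M=\Phi(X_{-T})\Phi(X_T)\prod_{t=-T}^{T-1}P(X_t,X_{t+1};d\Omega_t)\prod_{t=-T}^TdX_t .$$

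By (21) and $\mathcal H\ge0$, its total mass is at most $C\lambda$. For each route put

$$Z_\Gamma=\sum_{\{z_t\in X_t\}}\frac{\Psi(X_{-T}-z_{-T})\Psi(X_T-z_T)}{\Phi(X_{-T})\Phi(X_T)}\prod_{t=-T}^T\eta(z_t-\Gamma_t)\prod_{t=-T}^{T-1}r(\Omega_t;z_t,z_{t+1}).$$

At step $t$ we use the disc centered at $\Gamma_t$. Equations (19) and (10), together with $e^{-\mathcal H}\Psi=\Psi$, show that the marginal density of $X_0$ under $Z_\Gamma\,d\mathcal M$ is exactly $\Theta_x^2$.

For two routes we can write

$$\int Z_\Gamma Z_{\Gamma'}\,d\mathcal M=(h,\mathcal T_{-T}\cdots\mathcal T_{T-1}h),\qquad h(X,z,z')=\frac{\Psi(X-z)\Psi(X-z')}{\Phi(X)} .\tag{23}$$

The Hilbert space at time $t$ has measure $dX\sum_{z,z'\in X}\eta(z-\Gamma_t)\eta(z'-\Gamma_t')$. The operator $\mathcal T_t$ has kernel $\int P(X,Y;d\Omega)\,rr'$.

Split each space into the sectors $z\ne z'$ and $z=z'$. Since $h\le\Psi(X-z)$, the two components of $h$ have squared norms at most $n$ and $\int\eta^2$. By (14), $n\le C/\lambda$. Their norms are therefore bounded by the components of $C\lambda^{-1/2}(1,\sqrt\lambda)$.

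Let $\mathcal T_t^0$ act in the first sector with kernel (22). By (10), it applies $e^{-\mathcal H}$ to the other $N-1$ particles and averages the two marked points against probability densities. Hence $\|\mathcal T_t^0\|\le1$. Replacing every $\mathcal T_t$ in (23) by $\mathcal T_t^0$ gives

$$\mathcal Z=(\bar h,e^{-2T\mathcal H}\bar h),\qquad \bar h(X)=\int dz\,dz'\,\eta(z)\eta(z')\,h(X+z+z',z,z').$$

This number does not depend on the routes.

An operator with matrix-valued path weight $\mathsf K(\Omega)$ has norm at most $\|P_{\|\mathsf K\|}\|$. The bounded weights $\eta$ only change constants. Put $J_t=J(\Gamma_t-\Gamma'_t)$. By (a)–(c), the block norms of $\mathcal T_t-\mathcal T_t^0$ are bounded by the entries of

$$CJ_t\begin{pmatrix}\lambda&\sqrt\lambda\\ \sqrt\lambda&\lambda\end{pmatrix}.$$

After adding $\mathrm{diag}(1,0)$, this matrix has Hilbert–Schmidt norm at most $1+C\lambda J_t$.

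Expand (23) into blocks, splitting off $\mathcal T_t^0$ at each step. Bound each term by the corresponding term in the product of these $2\times2$ matrices. Omitting the term that equals $\mathcal Z$, we obtain

$$\Big|\int Z_\Gamma Z_{\Gamma'}\,d\mathcal M-\mathcal Z\Big|\le\frac C\lambda\Big[(1+\lambda)\prod_t(1+C\lambda J_t)-1\Big].\tag{24}$$

It remains to choose random routes that seldom approach each other. Consider all intervals $I=[i2^j,(i+2)2^j]$, with integers $i$ and $j\ge0$, contained in $[-T,0]$ or in $[0,T]$. Let $\Lambda_I$ be the tent function of height 1 on $I$. Let $\mathbf e_I$ be independent vectors, uniform in $[0,1]^2$. Set

$$\Gamma_t=\Big(1-\frac{|t|}T\Big)x+\sum_I|I|^{3/4}\Lambda_I(t)\,\mathbf e_I ,$$

using a shortest representative of $x$. The slopes are summable over $j$, so the steps are bounded by an absolute constant. We take $R-1$ larger than this constant.

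For integers $s<t$, let $b=\min(t-s,|t|,T-|t|)$. If $b\ge2$, choose $j$ with $2^j\le b/2<2^{j+1}$. Take the interval $I$ centered at the multiple of $2^j$ nearest to $t$. Then

$$I\subset(t-b,t+b),\qquad |I|>b/2,\qquad \Lambda_I(t)\ge1/2 .$$

The variable $\mathbf e_I$ does not affect the route at times up to $s$. It spreads $\Gamma_t$ uniformly over a square of side between $cb^{3/4}$ and $L$. Since $J$ is integrable, averaging over $\mathbf e_I$ alone bounds $J_t$ by $C(1+b)^{-3/2}$. The same bound is trivial for $b<2$. Its sum over $t>s$ is bounded uniformly in $s$ and $T$.

Expand the product in (24) and average the factors from the latest time to the earliest. For any fixed $\Gamma'$ and small $\lambda$,

$$\mathbb E_\Gamma\prod_t(1+C\lambda J_t)\le\sum_{j\ge0}(C\lambda)^j\le1+C\lambda .$$

Let $\bar Z_x$ be the average of $Z_\Gamma$ over the routes through $x$. Then $|\int\bar Z_x\bar Z_y\,d\mathcal M-\mathcal Z|\le C$ for all $x$ and $y$. The unknown $\mathcal Z$ cancels in the squared difference, so $\int(\bar Z_x-\bar Z_0)^2d\mathcal M\le C$.

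Passing to the marginal at time 0, and using Cauchy–Schwarz with the bound on the mass of $\mathcal M$, we get

$$\|\Theta_x-\Theta_0\|^2\le\int|\Theta_x^2-\Theta_0^2|\,dX\le\int|\bar Z_x-\bar Z_0|\,d\mathcal M\le C\sqrt\lambda .$$

This proves (11).

## IV. CONDENSATE DEPLETION BEYOND THE BOGOLIUBOV APPROXIMATION

### A. Condensate depletion

Let $\psi_x^\dagger$ create a particle with wave function $\eta(\cdot-x)$:

$$(\psi_x^\dagger\Psi)(X)=\sum_{z\in X}\eta(z-x)\Psi(X-z).$$

This vector has squared norm at most $C/\lambda$. Its average over $x$ has squared norm $n_0+L^{-2}$.

Pointwise, $\Theta_0^2\le\Phi\,\psi_0^\dagger\Psi$. Hölder's inequality, $\|\Theta_0\|=1$ and (21) give

$$(\Theta_0,\psi_0^\dagger\Psi)\ge\int\frac{\Theta_0^3}{\Phi}\,dX\ge\frac1{\|\Phi\|}\ge\frac c{\sqrt\lambda}.$$

By translation invariance, the same bound holds for $(\Theta_x,\psi_x^\dagger\Psi)$. By (11), replacing $\Theta_x$ with $\Theta_0$ costs at most $C\lambda^{-1/4}$. Averaging over $x$ gives $n_0+L^{-2}\ge c/\lambda$. Since $n\le C/\lambda$, this proves (i).

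To obtain a small depletion, we introduce the density contrast $\sigma$ and a short-distance contribution $n_s$:

$$\sigma^2=\langle\delta(x)^2\rangle,\qquad n_s=n-\langle\psi_x^\dagger\psi_x\rangle=L^{-2}\sum_{\mathbf k}(1-\hat\eta^2)N_{\mathbf k}.$$

The mean squared distance of $\psi_x^\dagger\Psi$ from its spatial average is $L^{-2}\sum_{\mathbf k\ne0}\hat\eta^2(N_{\mathbf k}+1)$. Its mean squared distance from any other fixed vector is at least as large. Hence

$$n-n_0\le n_s+L^{-2}\int dx\,\big\|\psi_x^\dagger\Psi-\lambda^{-1/2}\Theta_0\big\|^2 .$$

Split the vector inside the norm as

$$\Big[\psi_x^\dagger\Psi-\sqrt{\rho(x)/\lambda}\,\Theta_x\Big]+\frac{\sqrt{\rho(x)}-1}{\sqrt\lambda}\,\Theta_x+\frac{\Theta_x-\Theta_0}{\sqrt\lambda}.$$

Cauchy–Schwarz gives $0\le\psi_x^\dagger\Psi\le\sqrt{\rho(x)/\lambda}\,\Theta_x$. The first term therefore has squared norm at most the difference of the two squared norms, which equals $n_s$.

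For the second term, $(\sqrt\rho-1)^2\le\delta^2$, and the added point changes $\delta$ by at most $C\lambda$. Its squared norm is at most $(2\sigma^2+C\lambda^2)/\lambda$. The third term is bounded by (11). Thus

$$\lambda(n-n_0)\le4\lambda n_s+6\sigma^2+C\sqrt\lambda .$$

Next, a uniform coherent state of density $1/\lambda$ gives $E_0\le CL^2$. Since $\delta\ge-1$, we have $\mathcal V\ge-(\|U\|_\infty/2+g/6)\int\delta^2$. The kinetic energy therefore satisfies

$$\lambda E_{\rm kin}/L^2\le(\|U\|_\infty/2+g/6)\,\sigma^2+C\lambda .$$

Also $1-\hat\eta^2\le k^2$, so $n_s\le2E_{\rm kin}/L^2$. We conclude that

$$\lambda(n-n_0)\le(6+4\|U\|_\infty+2g)\,\sigma^2+C\sqrt\lambda .\tag{25}$$

The depletion of an arbitrarily large system is thus controlled by a local quantity.

To estimate $\sigma$, we transfer (7) to the quantum problem. For any smooth vector field $\mathbf b(X)$, expanding $\|\nabla\Psi-\mathbf b\Psi\|^2\ge0$ gives

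$$2E_{\rm kin}\ge\langle-\operatorname{div}\mathbf b-|\mathbf b|^2\rangle .$$

Choose

$$\mathbf b_i=\frac12\int dy\,\eta(y-x_i)\nabla\ln[\rho(y)+a],\qquad a>0 .$$

Jensen's inequality and integration by parts give

$$|\mathbf b|^2\le\frac1{4\lambda}\int\frac{|\nabla\rho|^2}{\rho+a},\qquad \operatorname{div}\mathbf b=-\frac1{2\lambda}\int\frac{|\nabla\rho|^2}{\rho+a}+\frac\lambda2\sum_i\int dy\,\frac{|\nabla\eta(y-x_i)|^2}{\rho(y)+a}.$$

A smooth nonnegative function of compact support satisfies $|\nabla\eta|^2\le C\eta$, so the last term is at most $CL^2$. Letting $a\to0$ yields $\langle\mathcal E[\rho]\rangle\le\lambda E_0+C\lambda L^2$.

Write $\delta=\sum_{\mathbf k}\delta_{\mathbf k}e^{i\mathbf k\cdot x}$ and $s_{\mathbf k}=\langle|\delta_{\mathbf k}|^2\rangle$, so that $\sum_{\mathbf k}s_{\mathbf k}=\sigma^2$. Under the hypotheses of (ii), inequality (7) becomes

$$c_0\Big[\langle p(\delta)\rangle+\sum_{\mathbf k}d(\mathbf k)^2s_{\mathbf k}\Big]\le\frac\varepsilon2\sigma^2+\frac{\lambda E_0}{L^2}+C\lambda .\tag{26}$$

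For $0<a\le1$ we have $\delta^2\le a+p(\delta)/a$. Take $a=\max(\varepsilon,0)/c_0+\sqrt\lambda$, with the constant $c_0$ of (26). Using $E_0\le CL^2$, we find

$$\sigma^2\le C_0\max(\varepsilon,0)+C\sqrt\lambda .\tag{27}$$

Finally, $|\lambda n-1|\le\sigma\le1/2$. Equations (25) and (27) prove (ii).

### B. Dipoles normal to the layer ($\theta=0$)

At any tilt, the finite range shifts the Bogoliubov threshold slightly. For $\varepsilon\le0$, the function $k^2/4+\hat\eta^2U$ is positive. At $(0,k_r)$ it equals $k_r^2/4-\hat\eta^2(k_r^2/4+\varepsilon)$, and $1-\hat\eta^2\le k_r^2\ell^2$. For small $\ell$, the spectrum of (4) therefore first touches zero at some $\varepsilon_\ell\in(0,C_0\ell^2]$.

Equation (2) covers this point. For $g=g_*$ it gives

$$\lim_{\ell\to0}\ \limsup_{\lambda\to0}\ \sup_{L\ge L_0}\ \frac{n-n_0}{n}\bigg|_{\varepsilon=\varepsilon_\ell}=0 .\tag{28}$$

For $\theta=0$ and $\varepsilon=\varepsilon_\ell$, the spectrum vanishes on a circle. The Bogoliubov depletion of this same Hamiltonian is then infinite for every $\lambda>0$. Its divergence reflects a failure of the approximation, since the exact ground state is almost completely condensed. For the other couplings with $0<g<2U(0)$, a condensate remains by (i).

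### C. Tilted dipoles ($\theta\ne0$)

For tilted dipoles, (2) and (28) hold on a whole interval of $g$. At the threshold $\varepsilon=0$ of Ref. [6], the exact depletion is at most $C\sqrt\lambda$ for every fixed $\ell$. No mesoscopic restriction on $L$ is needed.

To prove (iii), use a coherent trial state of density $(1+a\cos ky)/\lambda$. Here $k$ is the allowed momentum nearest $k_r$, and $0<a\le1/2$. The cubic mean-field term integrates to zero, so

$$\frac{\lambda E_0}{L^2}\le\frac{a^2}4\Big[\frac{k^2}4+\hat\eta(k)^2U(0,k)\Big]+C_0a^4+C\lambda .$$

For $\varepsilon\ge C_0\ell^2$ and large $L$, the bracket is at most $-\varepsilon/2$. Taking $a^2=c_0\varepsilon$ and then $\lambda$ small gives $\lambda E_0/L^2\le-c_0\varepsilon^2$. Equations (26) and (27) now imply

$$c_0\varepsilon\le\sigma^2\le C_0\varepsilon,\qquad \frac{\sum_{\mathbf k}d(\mathbf k)^2s_{\mathbf k}}{\sum_{\mathbf k}s_{\mathbf k}}\le C_0\varepsilon .\tag{29}$$

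This is the precise form of (iii). In the same state, $n_0/n\ge1-C_0\varepsilon$. Reference [6] suggested local density waves accompanied by short-range off-diagonal order. In the stabilized gas such waves occur just beyond the threshold, and the off-diagonal order is long-ranged.

## V. EXPERIMENTAL REALIZATIONS

Let $\bar n$ be the mean-field density in ordinary units, and write the three-body energy density as $g_3\bar n^3/6$. Then $\lambda=1/(\bar nz_0^2)$, and the condition $g=g_*$ reads

$$g_3\bar n^2=\frac34\,\frac{\hbar^2k_r^2}{2m}.$$

By (5), the parameter $\alpha$ includes the contribution $g_3\bar n$ to the contact coupling. Tunable three-body repulsion has been proposed for dipoles in bilayers [15].

For $\theta=0$ and $k_rz_0\to0$, the point $\varepsilon=0$, $g=g_*$ becomes the four-critical point found variationally and numerically in Ref. [7]. The stability of (7) under changes of $g$ at nonzero tilt is consistent with the continuous transitions found numerically in Ref. [8].

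The dysprosium parameters of Ref. [6] correspond to $\lambda\approx0.2$. We have not evaluated our constants, so the results are asymptotic and do not give a numerical depletion at that value.

## VI. DISCUSSION AND CONCLUSION

The finiteness of the Bogoliubov depletion at the roton threshold has been replaced here by a bound on the exact depletion in the thermodynamic limit. The bound includes all quantum corrections, extends beyond the threshold, and also applies where the Bogoliubov integral diverges.

Two separate mechanisms are involved. Long-range coherence follows from the large number of particles available for exchange, and it does not require a roton gap. The remaining depletion is controlled by the local density contrast, which nonlinear terms keep small. In this picture the tilt removes the resonance of three soft rotons, so that the three-body coupling no longer needs exact tuning.

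The results concern zero temperature, fixed chemical potential and the stabilized Hamiltonian (4). We have not shown that the Bogoliubov integral gives the leading coefficient of the depletion for tilted dipoles, and the exponent $1/2$ in (2) need not be optimal. Whether the density waves (29) have long-range crystalline order also remains open.
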